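\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newcommand{\Proof}{\par{\bf Proof: }}
\newcommand{\QED}{\ {\bf Q.E.D.}\par}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cH}{{\cal H}}
\newcommand{\gP}{{\mathfrak P}}
\newcommand{\rd}{{\rm rd}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Hom}{{\rm Hom}}

\begin{document}
\title{A conductor bound for the logarithmic derivatives of all Artin $L$-functions, and the modular height of C.M. abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
Let $\chi$ be an Artin character without trivial constituent and let $f_\chi$ be its conductor. We prove that $|L'(\chi,s)/L(\chi,s)|\leq C\log f_\chi$ for all real $s\geq1$, with an absolute constant $C$. Neither Artin's conjecture nor the Riemann hypothesis is assumed. It follows that the value predicted by Colmez for the Faltings height of a C.M. abelian variety is bounded by the logarithmic conductor of its type, uniformly in the dimension and the Galois group. The proof combines the geometry of numbers, Grothendieck's inequality and a theorem on the orbits of finite linear groups.
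\end{abstract}
\tableofcontents
\parindent=0pt
\parskip=5pt

\section{Introduction}

Let $E$ be a C.M. field of degree $2d$, Galois over $\Q$ with group $G$, and let $\Phi:G\to\{0,1\}$ be a type of $E$. Put $\Phi^\vee(g):=\Phi(g^{-1})$, and form scalar and convolution products with the Haar measure of mass $1$. Consider the two numbers
\begin{align*}
Z(\Phi)&:=-\sum_{\chi\ {\rm odd}}\langle\Phi*\Phi^\vee,\chi\rangle
\Big[2\frac{L'(\chi,0)}{L(\chi,0)}+\log f_\chi\Big],\\
\mu(\Phi)&:=\sum_{\chi\ {\rm odd}}\langle\Phi*\Phi^\vee,\chi\rangle\log f_\chi .
\end{align*}
Here $\chi$ runs over the odd irreducible characters of $G$, $L(\chi,s)$ is the Artin $L$-function and $f_\chi$ is the Artin conductor. Colmez \cite{C1} conjectured that an abelian variety $A$ with complex multiplication by $\cO_E$ of type $\Phi$ has modular height $h_{\rm Fal}(A)=d\,Z(\Phi)$. He proved this for abelian $G$, up to a multiple of $\log2$. K\"ohler and Roessler \cite{KR} recovered the abelian case, up to logarithms of ramified primes, from their arithmetic fixed point formula. The average of the formula over all types is proved in \cite{AGHM} and \cite{YZ}.

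To draw arithmetic consequences from such a formula, as in \cite{C2} and \cite{Ts}, one has to know the size of the logarithmic derivatives. For abelian $G$ this is a question about Dirichlet $L$-functions. For general $G$ the functions $L(\chi,s)$ are not known to be entire. If they are, the Hadamard product gives the one-sided estimate
$$
{\rm Re}\,\frac{L'(\chi,1)}{L(\chi,1)}\geq-\frac12\log f_\chi-O(\chi(1)).
$$
The usual unconditional substitutes are Brauer induction and the Chebotarev theorem for the splitting field. They lead to constants which depend on the group. This is the case in \cite{Ts}, and also in the bounds for $L(\chi,1)$ of Cho, Lemke Oliver and Zaman \cite{CLZ}. Our result removes this dependence.

\begin{theor}\label{MainTh}
There is an absolute constant $C$ with the following property. Let $\chi$ be the character of a complex representation of ${\rm Gal}(\overline\Q|\Q)$ with finite image and no trivial constituent. Then
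$$
\Big|\frac{L'(\chi,s)}{L(\chi,s)}\Big|\leq C\log f_\chi
$$
for every real number $s\geq1$.
\end{theor}

By induction to $\Q$, the same bound holds for Artin characters of any number field $F$, with the same $C$ and with $f_\chi$ replaced by $d_F^{\chi(1)}{\rm N}{\mathfrak f}_\chi$. We write $d_F$ for the absolute value of the discriminant and $\rd_F:=d_F^{1/[F:\Q]}$. For the modular height we obtain $|Z(\Phi)|\ll\mu(\Phi)$; see corollary \ref{MainCor}. Our results concern the analytic side of Colmez's formula, and we do not prove the formula itself.

The order of magnitude in theorem \ref{MainTh} cannot be lowered. Indeed, take a field $F$ with an infinite unramified tower in which some prime of $F$ splits completely. For $k$ in this tower, the logarithmic derivative of $\zeta_k/\zeta$ at $s=2$ has exactly the order $\log d_k$.

For quadratic characters, the theorem amounts to the absence of Landau--Siegel zeros, which was proved by OpenAI \cite{OAI}. That proof introduced polynomials of unequal degrees in the conjugates of an algebraic integer, together with the divisibility which Frobenius congruences impose on them. We borrow this idea. We use it in the form of an auxiliary polynomial, as do Kerr \cite{Ke} and, over a base field, Banks \cite{Ba}. Three further steps lead to an absolute constant. The first is a zero estimate whose loss does not grow with the degree of the field. The second passes from sets of embeddings to characters by Grothendieck's inequality, following the treatment of Cayley graphs by Conlon and Zhao \cite{CZ}. The third replaces the splitting field, which may be much too ramified, by a suitable subfield. Only the third step uses the classification of finite simple groups.

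Section 2 constructs this subfield. Section 3 contains the zero estimate. In section 4 we deduce from it an inequality for the action of Frobenius elements on the embeddings of a number field. Section 5 applies the inequality to $L$-functions and to heights. The constants implied by $\ll$ and $O$ are absolute unless we say otherwise.

\section{Finite linear groups and fields of small discriminant}

Let $V$ be a finite-dimensional complex vector space. For $g\in{\rm GL}(V)$, put
$$
\ell(g):={\rm rk}(g-1)/\dim V .
$$
This function is invariant under conjugation and inversion, and $\ell(gh)\leq\ell(g)+\ell(h)$. Hence $\ell([g,h])\leq2\ell(g)$, where $[g,h]:=ghg^{-1}h^{-1}$. A scalar $g$ with $\ell(g)<1$ is the identity. If $g$ has finite order, then
\begin{equation}\label{TraceEq}
{\rm Re}\,\Tr(g)/\dim V\geq1-2\ell(g).
\end{equation}
Suppose that a finite group $G$ acts irreducibly on $V$, and let $v\neq0$. We denote by $\ell_v(g)$ the proportion of the vectors of the orbit $Gv$ which are moved by $g$. One always has
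\begin{equation}\label{EasyEq}
\ell(g)\leq\ell_v(g).
\end{equation}
Indeed, let $\Pi$ be the orthogonal projector onto $\ker(g-1)$ for an invariant metric. By Schur's lemma, the mean of $\|\Pi v'\|^2$ over $v'\in Gv$ is $(1-\ell(g))\|v\|^2$, and this mean is at least $(1-\ell_v(g))\|v\|^2$. We shall need a converse.

\begin{theor}\label{GroupTh}
There is an absolute constant $C_0$ such that every irreducible complex representation $V$ of a finite group $G$ contains a vector $v\neq0$ with
$$
\ell_v(g)\leq C_0\,\ell(g)\quad\text{for all }g\in G.
$$
\end{theor}

The proof goes through the generalised Fitting subgroup. A similar reduction is used in \cite{GT} to study elements close to the identity. We quote two character estimates.
\begin{description}
\item[(G)] (Gluck \cite{Gl}) Let $Q$ be a finite quasisimple group of Lie type, outside a finite list. Then $|\psi(x)|\leq\frac{19}{20}\psi(1)$ for every non-trivial irreducible character $\psi$ and every non-central $x\in Q$.
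\item[(R)] (Roichman \cite{Ro}) There are absolute constants $b_0>0$ and $0<q_0<1$ such that, for $n>4$, the irreducible character $\psi_\lambda$ of $S_n$ satisfies
$$
|\psi_\lambda(y)|/\psi_\lambda(1)\leq\max(\lambda_1/n,\lambda_1'/n,q_0)^{b_0|y|}.
$$
Here $\lambda_1,\lambda'_1$ are the lengths of the first row and column of $\lambda$, and $|y|$ is the number of points moved by $y$.
\end{description}
If $\lambda_1\geq\lambda_1'$ and $\kappa:=n-\lambda_1$, then (R) gives, with $b:=b_0(1-q_0)$,
\begin{equation}\label{RoEq}
|\psi_\lambda(y)|/\psi_\lambda(1)\leq\exp(-b\kappa|y|/n).
\end{equation}

Let $Q$ be a finite quasisimple group with a faithful irreducible representation $U$. We call the pair {\it symmetric} if $Q\simeq A_n$ with $n\geq8$ and $U$ extends to $S_n$. Otherwise we call it {\it rigid}.

\begin{lemma}\label{RigidLem}
There is an absolute $c_1>0$ such that $\ell(x)\geq c_1$ for every rigid pair $(Q,U)$ and every non-central $x\in Q$.
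\end{lemma}
\Proof
Finitely many groups may be disregarded, and groups of Lie type are covered by (G) and (\ref{TraceEq}). By the classification, we may thus suppose that $Q$ is $A_n$ or its double cover $2.A_n$, with $n\geq8$. The commutator $y$ of $x$ with a lift of a suitable $3$-cycle has a non-trivial image in $A_n$, which moves at most $6$ points. As $\ell(y)\leq2\ell(x)$, it suffices to bound $\ell(y)$ from below.

If $Q=2.A_n$, then $y$ is a non-central element of a subgroup isomorphic to the quasisimple group $2.A_8$. The central involution is therefore a product of boundedly many conjugates of $y$. It acts as $-1$, so $\ell(y)\gg1$.

If $Q=A_n$, then $U$ is one of the two constituents of the restriction of some $\psi_\lambda$ with $\lambda$ self-conjugate, so that $\kappa\geq n/3$. Since $y$ commutes with a transposition, the two constituents have the same trace at $y$. We conclude by (\ref{RoEq}) and (\ref{TraceEq}).
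\QED

{\bf Proof of theorem \ref{GroupTh}:}
Write $V={\rm Ind}_H^GV'$ with $H$ minimal. Suppose that $v\in V'$ has the required property for $H$, with a constant $C_0\geq2$. The space $V$ is the direct sum of the translates of $V'$, and $Gv$ is equally distributed among them. The inequality holds on each translate preserved by $g$. On a cycle of $r\geq2$ translates, $g-1$ has rank at least $(r-1)\dim V'\geq\frac r2\dim V'$. Thus $v$ has the required property for $G$.

We may therefore assume that $G\subseteq{\rm GL}(V)$ is primitive. By Clifford's theorem, $V$ is isotypic under every normal subgroup. In particular, abelian normal subgroups consist of scalars. Let $F$ be the Fitting subgroup. Recall that the {\it components} of $G$ are its subnormal quasisimple subgroups. They commute with each other and with $F$, and the group $F^*$ which they generate with $F$ contains its own centraliser \cite[\S31]{As}. This centraliser thus consists of scalars. Under each component $Q$, the space $V$ is a multiple of a faithful irreducible representation $U_Q$, so we may speak of symmetric and rigid components.

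Let $Q_i\simeq A_{n_i}$, for $1\leq i\leq r$, be the symmetric components and let $A$ be their product. Extend $U_{Q_i}$ to a representation $U_i$ of $S_{n_i}$ whose partition $\lambda$ satisfies $\lambda_1\geq\lambda'_1$, and put $\kappa_i:=n_i-\lambda_1$. We have
$$
V=U_1\otimes\dots\otimes U_r\otimes W,
$$
where $A$ acts trivially on $W$. By Young's rule, $U_i$ contains a vector $u_i\neq0$ fixed by $S_{n_i-\kappa_i}$. We take $v:=u_1\otimes\dots\otimes u_r\otimes w$, with any $w\neq0$.

Since $\ell_v\leq1$, we need only consider elements $g$ with $\ell(g)$ below a small absolute constant. We determine their shape in four steps.

{\it (a) $g$ centralises $F$.} If $F$ had nilpotency class $c\geq3$, the $(c-1)$-th term of its lower central series would be abelian and normal in $G$. It would then be central, which is absurd. So $[F,F]\subseteq Z(F)$, and $Z(F)$ consists of scalars. For $x,x'\in F$, the scalar $[[g,x],x']$ has $\ell\leq4\ell(g)<1$ and is trivial. Hence $[g,x]$ lies in $Z(F)$, and it is trivial for the same reason.

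{\it (b) $g$ normalises every component $Q$.} Otherwise $gQg^{-1}$ commutes with $Q$, and $[[g,x],x']=[x^{-1},x']$ for $x,x'\in Q$. All commutators in $Q$ then have $\ell\leq4\ell(g)$. But the mean of $\Tr([x,x'])/\dim V$ over $Q\times Q$ equals $(\dim U_Q)^{-2}\leq1/4$. This contradicts (\ref{TraceEq}) if $\ell(g)<3/32$.

{\it (c) $g$ centralises every rigid component $Q$.} For $x\in Q$, lemma \ref{RigidLem} shows that $[g,x]$ is central in $Q$. It is thus a scalar, and hence trivial.

{\it (d) $g$ acts trivially on $W$.} Let $G_1$ be the normal subgroup of the elements which satisfy (a), (b) and (c). It contains $A$. An element $h\in G_1$ acts on $Q_i$ as conjugation by a unique $y_i(h)\in S_{n_i}$. Therefore
$$
h=y_1(h)\otimes\dots\otimes y_r(h)\otimes t(h)
$$
for a representation $t$ of $G_1$ on $W$. Since $V$ is isotypic under $G_1$ and $U_1\otimes\dots\otimes U_r$ is irreducible under $A$, the representation $t$ is isotypic. If all the $y_i(h)$ are even, then $1\otimes t(h)$ lies in $G$ and centralises $F^*$, so it is a scalar. In particular, the commutators in $t(G_1)$ are scalars.

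Put $\Sigma(g):=\sum_i\kappa_i|y_i(g)|/n_i$. By (\ref{TraceEq}) and (\ref{RoEq}) we have $1-2\ell(g)\leq e^{-b\Sigma(g)}$, whence
\begin{equation}\label{SigmaEq}
\Sigma(g)\leq4\ell(g)/b .
\end{equation}
A conjugate of $y_i(g)$ by a random element of $A_{n_i}$, or of $S_{n_i}$, falls outside $S_{n_i-\kappa_i}$ with probability at most $\kappa_i|y_i(g)|/n_i$. By (\ref{EasyEq}), this number bounds $\ell(y_i(g))$. It follows that
$$
\ell(t(g))\leq\ell(g)+\Sigma(g)<1/2 .
$$
The scalars $[t(g),t(h)]$ are therefore trivial. As $t$ is isotypic, $t(g)$ is a scalar, and so $t(g)=1$.

By (d) and (\ref{SigmaEq}), the conjugate of $g$ by a random element of $A$ moves $v$ with probability at most $4\ell(g)/b$. The same applies to every conjugate of $g$ in $G$. Averaging over these, we get $\ell_v(g)\leq4\ell(g)/b$.
\QED

We shall say that an irreducible Artin character {\it occurs in} a number field $k$ if it is a constituent of the permutation representation on $\Hom(k,\C)$.

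\begin{cor}\label{FieldCor}
Every non-trivial irreducible Artin character $\chi$ occurs in a number field $k$ such that
$$
\chi(1)(1+\log\rd_k)\ll\log f_\chi .
$$
\end{cor}
\Proof
Let $V$ afford $\chi$, choose $v$ as in theorem \ref{GroupTh}, and let $k$ be the fixed field of the stabiliser of $v$. Let $V_k$ be the permutation representation on $Gv$. For any subgroup $I$ of $G$, Burnside's formula gives
$$
\frac{{\rm codim}\,V_k^I}{[k:\Q]}=\frac1{|I|}\sum_{g\in I}\ell_v(g)\leq C_0\frac{{\rm codim}\,V^I}{\chi(1)} .
$$
The exponent of a prime in the conductor of $V$ is $\sum_{i\geq0}[G_0:G_i]^{-1}{\rm codim}\,V^{G_i}$, where the $G_i$ now denote the ramification groups. Moreover, $V_k$ has conductor $d_k$ \cite[Ch. VI]{Se}. Hence $\log\rd_k\leq C_0\log f_\chi/\chi(1)$. Finally $k\neq\Q$, so Minkowski's bound gives $\rd_k\geq\pi/2$.
\QED

\section{A zero estimate for rings of integers}

From now on, $k\neq\Q$ is a number field of degree $n$. We put
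$$
\Omega:=\Hom(k,\C),\qquad\delta:=\rd_k,\qquad{\cal E}:=1+\log\delta .
$$
For a polynomial $F$ in variables $X_\tau$ ($\tau\in\Omega$) and for $\alpha\in k$, we write $F(\alpha)$ for the value of $F$ at $(\tau(\alpha))_\tau$.

\begin{lemma}\label{ZeroLem}
Let $(m_\tau)_{\tau\in\Omega}$ be positive integers and let $M$ be an integer which is large enough in terms of $k$ and $(m_\tau)$. Put
$$
N_\tau:=Mm_\tau,\qquad R_\tau:=24\,\delta\sqrt{N_\tau N_{\bar\tau}}.
$$
Let $F\neq0$ be a complex polynomial of degree at most $N_\tau$ in each $X_\tau$. Then there is an $\alpha\in\cO_k$ such that $F(\alpha)\neq0$ and $|\tau(\alpha)|\leq R_\tau$ for all $\tau$.
\end{lemma}
\Proof
We shall multiply $F$ by a Gaussian and apply Poisson summation to the square of the modulus.

Consider first a single archimedean place $w=\{\tau,\bar\tau\}$, with completion $k_w=\R$ or $\C$. Let $N_w^-$ and $N_w^+$ be the minimum and maximum of $N_\tau,N_{\bar\tau}$. Let $\cH_w\subset L^2(k_w)$ consist of the functions $Pe^{-|z|^2/2}$, where $P$ is a polynomial of degree at most $N_\tau$ in $z$ and, if $w$ is complex, at most $N_{\bar\tau}$ in $\bar z$. Let $T_w(\xi)$ be the compression to $\cH_w$ of multiplication by $e^{i{\rm Re}(\bar\xi z)}$. Its norm is at most $1$, and we claim that
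\begin{equation}\label{BandEq}
\|T_w(\xi)\|\leq e^{-|\xi|^2/16}\quad\text{if }|\xi|\geq16\sqrt{N_w^-}.
\end{equation}
Let $a$ be the annihilation operator of a harmonic oscillator, so that $[a,a^*]=1$. It preserves the span of the first $N+1$ states and has norm $\sqrt N$ there. The unitary operator
$$
\exp i(\bar ua+ua^*)=e^{-|u|^2/2}\,e^{iua^*}e^{i\bar ua}
$$
therefore has a compression to this span of norm at most $\exp(-|u|^2/2+2|u|\sqrt N)$. This is at most $e^{-|u|^2/4}$ when $|u|\geq8\sqrt N$.

If $w$ is real, we take $a=(z+\partial_z)/\sqrt2$ and $u=\xi/\sqrt2$, and (\ref{BandEq}) follows. If $w$ is complex, $L^2(\C)$ is the tensor product of two oscillators, with
$$
a_1=\partial_{\bar z}+z/2,\qquad a_2=\partial_z+\bar z/2,\qquad z=a_1+a_2^* .
$$
The space $\cH_w$ is the tensor product of the spans of their first $N_{\bar\tau}+1$ and $N_\tau+1$ states. Multiplication by $e^{i{\rm Re}(\bar\xi z)}$ is a tensor product of two unitary operators of the above form, with $|u|=|\xi|/2$. We apply the estimate to the factor with fewer states, and (\ref{BandEq}) follows again.

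Fourier inversion and (\ref{BandEq}) give, for $\phi\in\cH_w$ and all $z$,
\begin{equation}\label{SupEq}
|\phi(z)|^2\ll N_w^+\|\phi\|^2 .
\end{equation}
The annihilation operators act on $P$ as derivatives. By Taylor's formula, $e^{|z|^2/2}\phi(z)$ is thus the value at $0$ of $e^{\sqrt2za}\phi$, respectively of $e^{\bar za_1+za_2}\phi$. These elements of $\cH_w$ have norm at most $\exp(2|z|\sqrt{N_w^+})\|\phi\|$. Hence (\ref{SupEq}) improves to
\begin{equation}\label{TailEq}
|\phi(z)|^2\ll N_w^+e^{-|z|^2/2}\|\phi\|^2\quad\text{if }|z|\geq8\sqrt{N_w^+}.
\end{equation}

Now put $r_w:=3\delta\sqrt{N_w^-}$ and use the coordinates $z_w=x_w/r_w$ on $k\otimes\R=\prod_wk_w$. The function $\phi(x):=F(x)\prod_we^{-|z_w|^2/2}$ is a non-zero element of $\bigotimes_w\cH_w$. We scale it to have norm $1$ in these coordinates.

The lattice dual to $\cO_k$ is the inverse different. Its non-zero elements $\beta$ have norm at least $1/d_k$ in absolute value, so $\|\beta\|:=\max_w|\beta_w|\geq1/\delta$. At a place realising this maximum, the character $e^{2\pi i\Tr(\beta x)}$ has a frequency $\xi$ with
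$$
|\xi|\geq2\pi r_w\|\beta\|\geq16\sqrt{N_w^-}\,\delta\|\beta\| .
$$
By (\ref{BandEq}), the corresponding Fourier integral of $|\phi|^2$ has modulus at most $\exp(-16M\delta^2\|\beta\|^2)$. The sum of these bounds over $\beta\neq0$ tends to $0$ as $M\to\infty$. The covolume of $\cO_k$ in the coordinates $z_w$ also tends to $0$. Poisson summation thus gives
$$
\sum_{\alpha\in\cO_k}|\phi(\alpha)|^2\geq1
$$
for large $M$, uniformly in $F$.

The condition $|\tau(\alpha)|>R_\tau$ means that $|z_w|>8\sqrt{N_w^+}$. The bounds (\ref{SupEq}) and (\ref{TailEq}) multiply on tensor products. They show that the points satisfying this condition for some $\tau$ contribute at most $M^{c}e^{-M}$ to the sum, where $c$ depends only on $k$ and $(m_\tau)$. So $\phi$ does not vanish at all the remaining points.
\QED

\section{An inequality for Frobenius elements}

Let $L\subset\C$ be the Galois closure of $k$. Its group $G$ acts transitively on $\Omega$. For a prime $p$, choose uniformly a prime $\gP$ of $L$ above $p$, and then choose uniformly an element of its Frobenius coset. This defines a conjugation invariant probability measure $\mu_p$ on $G$. Put
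$$
P_p(\tau,\omega):=\mu_p\{\gamma\in G:\gamma\tau=\omega\}\qquad(\tau,\omega\in\Omega).
$$

\begin{prop}\label{FrobProp}
Let $(m_\tau)_{\tau\in\Omega}$ be positive real numbers and put
$$
\Theta_\tau:=\sum_p\frac{\log p}p\sum_{\omega\in\Omega}P_p(\tau,\omega)\min\Big(1,\frac{m_\tau}{p\,m_\omega}\Big).
$$
Then
$$
\sum_\tau m_\tau\Theta_\tau\geq\sum_\tau m_\tau\Big(\log m_\tau-\frac1n\sum_\omega\log m_\omega-O({\cal E})\Big).
$$
\end{prop}
\Proof
By continuity and homogeneity, we may assume that the $m_\tau$ are integers. Take $M$, $N_\tau$ and $R_\tau$ as in lemma \ref{ZeroLem}. Let $\cal I$ be the set of multi-indices $e$ with $0\leq e_\tau\leq N_\tau$, and let $\cal P$ be the $L$-vector space spanned by the monomials $X^e$ with $e\in\cal I$. We first construct a lattice of polynomials in $\cal P$ which take integral values on $\cO_k$.

Let $\gP$ lie above $p$ and let $\gamma$ be in its Frobenius coset. We call $\tau$ {\it unramified at} $\gP$ if it is fixed by the inertia group. In that case $\tau(\alpha)$ and $\gamma\tau(\alpha)$ lie in the inertia field, and so
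\begin{equation}\label{CongEq}
\tau(\alpha)^p\equiv\gamma\tau(\alpha)\pmod{p\,\cO_{L,\gP}}\qquad(\alpha\in\cO_k).
\end{equation}
Let $\eta_p$ be the proportion of the $\tau$ which are ramified at a given $\gP$. By transitivity, it is also the proportion of the $\gP$ above $p$ at which a given $\tau$ is ramified. A prime of $k$ with ramification index $r\geq2$ divides the different at least $r-1\geq r/2$ times. Thus $\eta_p\leq2v_p(d_k)/n$, and
\begin{equation}\label{RamEq}
\sum_p\eta_p\frac{\log p}p\leq\log\delta .
\end{equation}

For $e\in\cal I$, put $j_\tau(e):=0$ if $\tau$ is ramified at $\gP$. Otherwise put
$$
j_\tau(e):=\begin{cases}
\lfloor e_\tau/p\rfloor&\text{if }\gamma\tau=\tau,\\
\min(\lfloor e_\tau/p\rfloor,\,N_{\gamma\tau}-e_{\gamma\tau})&\text{if }\gamma\tau\neq\tau .
\end{cases}
$$
Define
$$
F_e:=\prod_\tau X_\tau^{\,e_\tau-pj_\tau(e)}\Big(\frac{X_\tau^p-X_{\gamma\tau}}p\Big)^{j_\tau(e)} .
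$$
The choice of $j_\tau(e)$ ensures that $F_e\in\cal P$. By (\ref{CongEq}), the values of $F_e$ on $\cO_k$ are integral at $\gP$. Furthermore, $F_e$ is the sum of $p^{-\sum_\tau j_\tau(e)}X^e$ and of terms of lower total degree. The $F_e$ therefore span an $\cO_{L,\gP}$-lattice in $\cal P$, which is the standard one for large $p$. These local lattices define an $\cO_L$-lattice $\Lambda$, whose elements map $\cO_k$ to $\cO_L$.

The covolume of $\Lambda$ is that of the standard lattice multiplied by $\exp(-|G||{\cal I}|\,\Gamma)$, where
$$
\Gamma:=\sum_\tau\sum_p\bar j_{\tau,p}\log p
$$
and $\bar j_{\tau,p}$ is the mean of $j_\tau(e)$ over $e\in\cal I$ and over the $\gP$ above $p$.

Let us estimate $\Gamma$. Suppose that $\tau$ is unramified at $\gP$ and that $\omega:=\gamma\tau\neq\tau$. Then $e_\tau$ and $e_\omega$ are independent. The mean of $\lfloor e_\tau/p\rfloor$ is at least $N_\tau/(2p)-1$. The probability that $N_\omega-e_\omega<N_\tau/p$ is at most $\min(1,m_\tau/(pm_\omega))+1/M$. So the mean of $j_\tau(e)$ over $e$ is at least
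$$
\frac{N_\tau}{2p}\Big(1-\min\Big(1,\frac{m_\tau}{p\,m_\omega}\Big)-\frac1M\Big)-1 .
$$
This bound also holds if $\omega=\tau$. We average over $\gP$, multiply by $\log p$ and sum over $p\leq N_\tau$. By (\ref{RamEq}) and the estimates of Chebyshev and Mertens, we find for large $M$
\begin{equation}\label{GainEq}
\Gamma\geq\sum_\tau\frac{N_\tau}2\big(\log N_\tau-\Theta_\tau-O({\cal E})\big).
\end{equation}

For a bound in the other direction, put
$$
\rho:=\frac1n\sum_\omega\log R_\omega=\log(24\,\delta M)+\frac1n\sum_\omega\log m_\omega
$$
and define $B$ by $\log B=-\Gamma+\rho\sum_\tau N_\tau/2+\frac12\log\rd_L$. The mean of $\sum_\tau e_\tau\log R_{\sigma\tau}$ over $e\in\cal I$ and $\sigma\in G$ is $\rho\sum_\tau N_\tau/2$. Minkowski's theorem thus provides a non-zero $F=\sum_ec_eX^e\in\Lambda$ with
$$
|\sigma(c_e)|\leq B\prod_\tau R_{\sigma\tau}^{-e_\tau}\qquad(e\in{\cal I},\ \sigma\in G).
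$$
Take $\alpha$ as in lemma \ref{ZeroLem}. Then $F(\alpha)$ is a non-zero algebraic integer, and all its conjugates have modulus at most $|{\cal I}|B$. Hence $|{\cal I}|B\geq1$, that is,
$$
\Gamma\leq\rho\sum_\tau\frac{N_\tau}2+\log|{\cal I}|+\frac12\log\rd_L .
$$
When this is compared with (\ref{GainEq}), the terms in $M\log M$ cancel. We divide by $M/2$ and let $M$ tend to infinity.
\QED

\section{Application of the inequality to Artin $L$-functions}

For a matrix $\Delta$ indexed by $\Omega$ and subsets $S,T\subseteq\Omega$, we write $\Delta(S,T)$ for the sum of its entries over $S\times T$. We shall use Grothendieck's inequality \cite{Pi} in the following form: if $\Delta$ is real and $u_\tau,u'_\omega$ are unit vectors of a real Hilbert space, then
\begin{equation}\label{GrEq}
\Big|\sum_{\tau,\omega}\Delta(\tau,\omega)\langle u_\tau,u'_\omega\rangle\Big|\leq8\max_{S,T}|\Delta(S,T)| .
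\end{equation}
The next lemma turns one-sided information into a bound for eigenvalues.

\begin{lemma}\label{CutLem}
Let $\Delta$ be a real matrix indexed by $\Omega$, whose rows sum to zero, and let $B\geq0$. Suppose that the diagonal entries are at least $-B$ and that
\begin{equation}\label{OneSideEq}
\Delta(S,T)+\frac1{28}\Delta(S',T)\geq-nB
\end{equation}
for every partition $\Omega=S\sqcup S'\sqcup T$. Let $\lambda\in\C$, and let $(u_\omega)$ be unit vectors of a complex Hilbert space such that $\sum_\omega\Delta(\tau,\omega)u_\omega=\lambda u_\tau$ for all $\tau$. Then $|\lambda|\leq272B$.
\end{lemma}
\Proof
Put $K:=\frac1n\max_{S,T}|\Delta(S,T)|$ and $\eta:=B+K/28$. By (\ref{OneSideEq}), we have $\Delta(S,T)\geq-n\eta$ whenever $S$ and $T$ are disjoint. In particular
$$
\Delta(S,S)=-\Delta(S,\Omega\setminus S)\leq n\eta .
$$
If $S$ is split at random into $S_1$ and $S_2$, the mean of $\Delta(S_1,S_2)$ is one quarter of the sum of the off-diagonal entries over $S\times S$. Hence
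$$
\Delta(S,S)\geq-n(4\eta+B).
$$
For disjoint $S$ and $T$ we deduce that
$$
\Delta(S,T)=-\Delta(S,S)-\Delta(S,\Omega\setminus(S\cup T))\leq n(5\eta+B).
$$
For arbitrary $S$ and $T$ we have
$$
\Delta(S,T)=\Delta(S\setminus T,T)+\Delta(S\cap T,T\setminus S)+\Delta(S\cap T,S\cap T).
$$
Thus $K\leq14\eta+3B=17B+K/2$, and $K\leq34B$.

Finally, choose $\theta$ of modulus $1$ with $\theta\lambda=|\lambda|$. Apply (\ref{GrEq}) to the real part of the scalar product and to $u'_\omega:=\theta u_\omega$. This gives $n|\lambda|\leq8nK$.
\QED

For $x\geq1$, define the matrix
$$
\Delta_x(\tau,\omega):=\sum_{p\leq x}\frac{\log p}p\Big(P_p(\tau,\omega)-\frac1n\Big).
$$
Its rows sum to zero.

\begin{lemma}\label{WeightLem}
The matrix $\Delta_x$ satisfies (\ref{OneSideEq}) with $B=O({\cal E})$, uniformly in $x$.
\end{lemma}
\Proof
We apply proposition \ref{FrobProp} with $m_\tau=x$ on $S$, $m_\tau=x/28$ on $S'$ and $m_\tau=1$ on $T$. The ratio $m_\tau/m_\omega$ is at most $x$ if $\tau\notin T$ and $\omega\in T$, and it is at most $28$ otherwise. Since $\sum_{p>x}x\log p/p^2\ll1$, Mertens' estimate gives
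$$
\Theta_\tau\leq\Delta_x(\{\tau\},T)+\frac{|T|}n\log x+O(1)\qquad(\tau\notin T),
$$
whereas $\Theta_\tau\ll1$ for $\tau\in T$. The quantity $\log m_\tau-\frac1n\sum_\omega\log m_\omega$ is at least $\frac{|T|}n\log x-\log28$ for $\tau\notin T$, and at least $-\log x$ for $\tau\in T$. We insert these bounds and divide by $x$.
\QED

For a character $\chi$ of $G$, put $\chi(p):=\int\chi\,d\mu_p$. This is the trace of Frobenius on the invariants of inertia. For real $s>1$ we thus have
\begin{equation}\label{EulerEq}
-\frac{L'(\chi,s)}{L(\chi,s)}=D_\chi(s)+O(\chi(1)),\qquad D_\chi(s):=\sum_p\frac{\chi(p)\log p}{p^s}.
\end{equation}
Suppose that $\chi$ is irreducible and non-trivial, and that it occurs in $k$. Then there is an equivariant family $(u_\omega)_{\omega\in\Omega}$ of unit vectors in the space of $\chi$, and $\sum_\omega u_\omega=0$. By Schur's lemma,
\begin{equation}\label{EigenEq}
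\sum_\omega\Big(P_p(\tau,\omega)-\frac1n\Big)u_\omega=\frac{\chi(p)}{\chi(1)}\,u_\tau .
\end{equation}
To apply lemma \ref{CutLem}, it remains to control the diagonal. We begin with a crude bound.

\begin{lemma}\label{CrudeLem}
Let $\chi$ be a non-trivial irreducible character occurring in $k$. For $s>1$,
$$
|D_\chi(s)|\ll\chi(1)\Big({\cal E}+\log\Big(2+\frac1{n(s-1)}\Big)\Big).
$$
\end{lemma}
\Proof
The diagonal entries of $\Delta_x$ are at least $-(\log x+O(1))/n$. Lemmata \ref{CutLem} and \ref{WeightLem}, together with (\ref{EigenEq}), give
\begin{equation}\label{SharpEq}
\Big|\sum_{p\leq x}\frac{\chi(p)\log p}p\Big|\ll\chi(1)\Big({\cal E}+\frac{\log x}n\Big).
\end{equation}
We reduce the last term by enlarging $k$. Put $N:=2+(\log x)/n$, and let $k_0$ be the largest subfield of $k$ which is abelian over $\Q$. The product of the primes ramified in $k_0$ is at most $\rd_{k_0}^2\leq\delta^2$. By Chebyshev's estimate, there is a prime $q$ unramified in $k_0$ with $N+1\leq q\ll N+{\cal E}$. Then $k\cap\Q(\zeta_q)=\Q$. So $k(\zeta_q)$ has degree at least $nN$ and root discriminant at most $\delta q$, and $\chi$ occurs in it. Applying (\ref{SharpEq}) to this field, we get
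$$
\Big|\sum_{p\leq x}\frac{\chi(p)\log p}p\Big|\ll\chi(1)\Big({\cal E}+\log\Big(2+\frac{\log x}n\Big)\Big).
$$
Now $D_\chi(s)$ is the mean of these partial sums for the probability measure $(s-1)x^{-s}dx$ on $[1,\infty[$. The mean of $\log x$ is $1/(s-1)$, and we conclude by Jensen's inequality.
\QED

\begin{prop}\label{FieldProp}
Let $\chi$ be a non-trivial irreducible character occurring in $k$. For all real $s\geq1$,
$$
\Big|\frac{L'(\chi,s)}{L(\chi,s)}\Big|\ll\chi(1)(1+\log\rd_k).
$$
\end{prop}
\Proof
The case $s\geq2$ is trivial. Since $L(\chi,s)$ is holomorphic and non-zero at $s=1$, we may suppose that $1<s<2$. Consider
$$
\Delta^s:=(s-1)\int_1^\infty\Delta_x\,x^{-s}dx .
$$
The condition (\ref{OneSideEq}) is linear, so $\Delta^s$ satisfies it with $B=O({\cal E})$. By (\ref{EigenEq}), the last hypothesis of lemma \ref{CutLem} holds for $\Delta^s$ with $\lambda=D_\chi(s)/\chi(1)$. In view of (\ref{EulerEq}), it suffices to prove that the diagonal entries of $\Delta^s$ are at least $-O({\cal E})$.

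These entries are all equal, because the $\mu_p$ are invariant under conjugation. Their sum is $D_{\psi}(s)$, where $\psi$ is the permutation character of $\Omega$ minus the trivial character. Note that $L(\psi,s)=\zeta_k(s)/\zeta(s)$. Put
$$
{\cal L}:=n{\cal E}=n+\log d_k,\qquad Y(s):=\sum_\varrho{\rm Re}\,\frac1{s-\varrho},
$$
where $\varrho$ runs over the non-trivial zeros of $\zeta_k$. All the terms of $Y(s)$ are positive. The Hadamard product gives
\begin{equation}\label{HadEq}
-\frac{\zeta'_k(s)}{\zeta_k(s)}=\frac1{s-1}-Y(s)+O({\cal L}),
\end{equation}
and hence $D_\psi(s)=-Y(s)+O({\cal L})$. So we have to show that $Y(s)\ll\cal L$.

Let $\beta\in\,]0,1[$ be a real zero of $\zeta_k$ and put $y:=1/(n(1-\beta))$. We apply lemma \ref{CrudeLem} to the constituents of $\psi$ at the point $2-\beta$. This gives
$$
\frac{ny}2\leq Y(2-\beta)\ll n({\cal E}+\log(2+y)).
$$
It follows that $y\ll\cal E$, that is, $1-\beta\gg1/\cal L$. By \cite[Lemma 3]{St}, any zero of $\zeta_k$ at distance less than $1/(4\log d_k)$ from $1$ is real. Therefore all zeros satisfy $|1-\varrho|\gg1/\cal L$.

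Put $s_0:=1+1/\cal L$. The left side of (\ref{HadEq}) is positive, so $Y(s)\ll\cal L$ for $s\geq s_0$. For $1<s<s_0$ we have
$$
|s_0-\varrho|\leq|s-\varrho|+1/{\cal L}\ll|s-\varrho|,\qquad{\rm Re}(s-\varrho)\leq{\rm Re}(s_0-\varrho).
$$
Comparing term by term, we obtain $Y(s)\ll Y(s_0)\ll\cal L$.
\QED

{\bf Proof of theorem \ref{MainTh}:}
Both $L'/L$ and $\log f_\chi$ are additive in $\chi$, so we may assume that $\chi$ is irreducible. Apply proposition \ref{FieldProp} to the field provided by corollary \ref{FieldCor}.
\QED

We return to the modular height. It is normalised as in \cite{KR} and \cite{YZ}, by the metric $\|\alpha\|^2=(2\pi)^{-d}|\int\alpha\wedge\bar\alpha|$ on top-degree holomorphic forms.

\begin{cor}\label{MainCor}
There is an absolute constant $C'$ such that the following holds for every C.M. field $E$, of any degree $2d$.
\begin{description}
\item[(a)] If $E$ is Galois over $\Q$, then $|Z(\Phi)|\leq C'\mu(\Phi)$ for every type $\Phi$. In particular, $|h_{\rm Fal}(A)|\leq C'd\,\mu(\Phi)$ for every abelian variety $A$ of type $(\cO_E,\Phi)$ which satisfies Colmez's formula.
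\item[(b)] Let $E^+$ be the maximal totally real subfield of $E$. For each type $\Phi$, let $A_\Phi$ be an abelian variety of type $(\cO_E,\Phi)$. Then
$$
\Big|\frac1{2^d}\sum_\Phi h_{\rm Fal}(A_\Phi)\Big|\leq C'\log(d_E/d_{E^+}).
$$
\end{description}
\end{cor}
\Proof
Let $\chi$ be a character of a representation on which complex conjugation acts as $-1$. The functional equation gives
$$
\frac{L'(\chi,0)}{L(\chi,0)}+\frac{L'(\bar\chi,1)}{L(\bar\chi,1)}=-\log f_\chi+\chi(1)\big(\log2\pi-\Gamma'(1)\big).
$$
By theorem \ref{MainTh} and corollary \ref{FieldCor}, it follows that $|L'(\chi,0)/L(\chi,0)|\ll\log f_\chi$. The function $\Phi*\Phi^\vee$ is positive definite, so its scalar products with characters are non-negative. This proves (a).

For (b), let $\chi$ be the character induced to $\Q$ by the quadratic character of $E|E^+$. Its conductor is $d_E/d_{E^+}$. By \cite{AGHM} and \cite{YZ}, the average in (b) equals $-\frac12L'(\chi,0)/L(\chi,0)-\frac14\log f_\chi$.
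\QED

{\bf Remark.} If one wishes to avoid the classification of finite simple groups, one can apply proposition \ref{FieldProp} to the splitting field of an irreducible $\chi$. Its root discriminant is at most $f_\chi$ \cite[Lemma 4.2]{CLZ}. This gives theorem \ref{MainTh} with $C\chi(1)$ in place of $C$.

\begin{thebibliography}{AGHM}
\bibitem[AGHM]{AGHM} F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, Faltings heights of abelian varieties with complex multiplication, Ann. of Math. {\bf 187} (2018).
\bibitem[As]{As} M. Aschbacher, {\it Finite group theory}, 2nd ed., Cambridge University Press, 2000.
\bibitem[Ba]{Ba} W. D. Banks, Landau--Siegel zeros over a base field and effective Brauer--Siegel, arXiv:2610.31402.
\bibitem[C1]{C1} P. Colmez, P\'eriodes des vari\'et\'es ab\'eliennes \`a multiplication complexe, Ann. of Math. {\bf 138} (1993).
\bibitem[C2]{C2} P. Colmez, Sur la hauteur de Faltings des vari\'et\'es ab\'eliennes \`a multiplication complexe, Compositio Math. {\bf 111} (1998).
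\bibitem[CLZ]{CLZ} P. J. Cho, R. J. Lemke Oliver, A. Zaman, Effective Brauer--Siegel theorems for Artin $L$-functions, arXiv:2510.02309.
\bibitem[CZ]{CZ} D. Conlon, Y. Zhao, Quasirandom Cayley graphs, Discrete Analysis (2017), arXiv:1603.03025.
\bibitem[Gl]{Gl} D. Gluck, Sharper character value estimates for groups of Lie type, J. Algebra {\bf 174} (1995).
\bibitem[GT]{GT} R. M. Guralnick, P. H. Tiep, A problem of Koll\'ar and Larsen on finite linear groups and crepant resolutions, J. Eur. Math. Soc. {\bf 14} (2012).
\bibitem[Ke]{Ke} B. Kerr, A simpler proof that there are no Landau--Siegel zeros, arXiv:2610.21099.
\bibitem[KR]{KR} K. K\"ohler, D. Roessler, A fixed point formula of Lefschetz type in Arakelov geometry IV: the modular height of C.M. abelian varieties, J. reine angew. Math. {\bf 556} (2003).
\bibitem[OAI]{OAI} OpenAI, Uniform exclusion of Landau--Siegel zeros, preprint, October 2026, github.com/openai/math.
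\bibitem[Pi]{Pi} G. Pisier, Grothendieck's theorem, past and present, Bull. Amer. Math. Soc. {\bf 49} (2012).
\bibitem[Ro]{Ro} Y. Roichman, Upper bound on the characters of the symmetric groups, Invent. Math. {\bf 125} (1996).
\bibitem[Se]{Se} J.-P. Serre, {\it Local fields}, Springer, 1979.
\bibitem[St]{St} H. M. Stark, Some effective cases of the Brauer--Siegel theorem, Invent. Math. {\bf 23} (1974).
\bibitem[Ts]{Ts} J. Tsimerman, The Andr\'e--Oort conjecture for ${\cal A}_g$, Ann. of Math. {\bf 187} (2018).
\bibitem[YZ]{YZ} X. Yuan, S.-W. Zhang, On the averaged Colmez conjecture, Ann. of Math. {\bf 187} (2018).
\end{thebibliography}
\end{document}
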